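\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Problem}{Problem}

\def\inv{^{-1}}
\def\ol#1{\overline{#1}}
\def\til#1{\widetilde{#1}}
\def\gen#1{\langle #1\rangle}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\la{\lambda}
\def\fV{\mathfrak{V}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cB{\mathcal{B}}
\def\cI{\mathcal{I}}
\def\cH{\mathscr{H}}
\def\Fp{\mathbb{F}_p}
\def\Zp{\mathbb{Z}_p}
\def\NN{\mathbb{N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lw}{lw}

\begin{document}

\title[Tarski's problem for free profinite groups]{Tarski's decision problem for free profinite and free pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
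The elementary theory of a non-abelian free pro-$p$ group, and that of a non-abelian free profinite group, is shown to be undecidable. More generally, true second order arithmetic is reducible to the theory of every non-abelian free pro-$\mathfrak{V}$ group, where $\mathfrak{V}$ is an extension closed variety of finite groups. If $\mathfrak{V}$ involves at least two primes, then the free pro-$\mathfrak{V}$ groups of ranks $\aleph_0,\aleph_1,\aleph_2,\dots$ have pairwise distinct theories. The proofs rest on malnormal subgroups, which are constructed by means of covering graphs in tree-like Cayley graphs and of the Magnus embedding.
\end{abstract}

\maketitle

\section{Introduction}
All non-abelian free groups have the same elementary theory \cite{KM,Sela}, and this theory is decidable \cite{KM}. These theorems answer two questions of Tarski. Both questions also arise for free profinite and free pro-$p$ groups, viewed as abstract groups; see \cite{CKR} for steps towards a pro-$p$ version of the methods used for free groups. Finite ranks are easily told apart in this setting. Indeed, Jarden and Lubotzky \cite{JL} proved that a finitely generated profinite group is determined, among profinite groups, by its theory, and Nies, Segal and Tent \cite{NST} showed that a single sentence often suffices. The decision problem, however, has to our knowledge remained open, both for free pro-$p$ and for free profinite groups. Nilpotent quotients do not settle it. Mal'c\'ev's correspondence \cite{Mal} recovers from a free pro-$p$ group only the ring $\Zp$, whose theory is decidable \cite{AK}.

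In this paper the decision problem is solved in the negative, for every non-trivial extension closed variety $\fV$ of finite groups. We prove that true second order arithmetic is many-one reducible to the theory of each free pro-$\fV$ group of rank at least $2$ (Theorem~\ref{main}). For free profinite, free prosolvable and free pro-$p$ groups of finite rank this determines the degree of the theory exactly. If $\fV$ involves two primes, then the question on elementary equivalence has a negative answer even for infinite ranks (Corollary~\ref{ranks}). The nearest earlier results known to us concern other structures or other languages. Kharlampovich and Myasnikov \cite{KMLie} proved undecidability for free Lie algebras of characteristic zero. Cherlin, van den Dries and Macintyre \cite{CDM} coded graphs in projective profinite groups, using the language of systems of finite quotients. In that language the free profinite groups of infinite rank share a single decidable theory.

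We start from Auinger's approach \cite{Au} to the Ribes--Zalesski{\u\i} theorem, which continues his work with Steinberg \cite{AS}. There a subgroup is represented by a covering graph inside a profinite Cayley graph, and a count of edge traversals in a universal extension shows that such graphs have connected intersections. We apply this to a covering graph and one of its own translates. The outcome is that every countably based projective profinite group is a \emph{malnormal} subgroup of the free profinite group of rank $2$, which sharpens an embedding theorem of Lubotzky and van den Dries \cite{LvdD}. Centralizers can then be prescribed with great freedom. In a free pro-$p$ group the centralizers of non-trivial elements are procyclic, so a further argument is needed. Here we show that certain malnormal subgroups are defined by a single equation. (In an abstract free group, by contrast, all proper definable subgroups are cyclic \cite{KMdef}.) Chains of these subgroups, together with another count of edges, code the finite subsets of $\Zp$. The coding of finite sets by divisors, and their use to define $\NN$, go back to R.~M.~Robinson \cite{Rob}.

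Section~\ref{prelim} fixes notation and lists the results we quote. Section~\ref{malnormal} contains the constructions of malnormal subgroups. Section~\ref{theories} draws the logical consequences, first for varieties involving two primes and then for $p$-groups.

\section{Covering graphs, free pro-$\fV$ groups, and power series}\label{prelim}
Throughout, $\fV$ is a non-trivial class of finite groups closed under subgroups, quotients and extensions. It \emph{involves} the prime $p$ if $C_p\in\fV$, and it then contains all finite $p$-groups. Subgroups of profinite groups are closed, morphisms are continuous, and $\gen{X}$ denotes the closed subgroup generated by $X$. Infinite bases converge to $1$. The \emph{weight} of a profinite group is the least cardinality of a base of its topology. Standard facts on profinite groups are taken from \cite{RZbook}. We write $g^h=h\inv gh$ and $[g,h]=g\inv g^h$. A subgroup $H$ of $G$ is \emph{malnormal} if $H\cap H^g=1$ for all $g\in G\setminus H$. Malnormality is transitive and is preserved by intersections.

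Let $F$ be the abstract free group on a finite set $A$, $|A|\ge2$, and let $\cG$ be its pro-$\fV$ completion. For an $A$-generated group $G$, the Cayley graph $\Ga(G)$ has an edge labelled $a$ from $g$ to $ga$ for all $g\in G$ and $a\in A$; the group $G$ acts on it freely from the left. The value in $G$ of a word, or of an element of $\cG$, is denoted $[\,\cdot\,]_G$. A profinite graph is \emph{connected} if its finite quotients are. By \cite[Corollary 4.7]{Au} the graph $\Ga(\cG)$ is \emph{tree-like}. In particular, a non-empty intersection of two connected subgraphs of $\Ga(\cG)$ is connected.

We shall also use the edge count which underlies that result. Let $G\in\fV$ be $A$-generated and let $\fV$ involve $p$. For $w\in F$ let $c(w)\in\Fp[G\times A]$ record the signed numbers of traversals of the edges of $\Ga(G)$ by the path with label $w$ starting at $1$. Then
\begin{equation}\label{chain}
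c(uv)=c(u)+[u]_G\,c(v),\qquad \partial c(w)=[w]_G-1,
\end{equation}
where $\partial\colon\Fp[G\times A]\to\Fp[G]$ is the boundary map. So $w\mapsto(c(w),[w]_G)$ is a morphism to $\Fp[G\times A]\rtimes G\in\fV$. Its image is Gasch\"utz's extension, the $A$-universal $C_p$-extension of \cite{Au}. Hence $c$ extends continuously to $\cG$, and \eqref{chain} persists.

Let $H\le F$ be finitely generated, with core (Stallings) graph $\cH$. Then $H$ is malnormal if and only if no non-empty reduced word labels closed paths at two distinct vertices of $\cH$ \cite[Section 9]{KaM}. The group $H$ is \emph{$\fV$-extendible} if $\cH$ embeds in the Schreier graph of a permutation group $T\in\fV$ generated by $A$. In this case $H$ is a free factor of a subgroup of $F$ which is open in the pro-$\fV$ topology, so its closure $\ol H$ in $\cG$ is free pro-$\fV$ on any basis of $H$. The closure in $F$ of a finitely generated subgroup, for the pro-$p$ topology, is finitely generated and extendible with a $p$-group $T$ \cite{MSW,RZp}.

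As in \cite[Section 2]{Au}, the \emph{covering graph} $\cH^G\subseteq\Ga(G)$ is spanned by the paths from $1$ whose labels can be read in $\cH$ from the base point. It is connected and invariant under $[H]_G$. If $H$ is extendible and $G\twoheadrightarrow T$, there is a label preserving morphism $\rho\colon\cH^G\to\cH$ whose vertex fibres are right cosets of $[H]_G$. The graph $\cH^{\cG}=\varprojlim\cH^G$ is a connected $\ol H$-invariant subgraph of $\Ga(\cG)$.

Now let $\cG$ be the free pro-$p$ group on $A$. The Magnus embedding $a\mapsto1+\xi_a$ identifies $\cG$ with a group of units of the algebra $\cM$ of power series over $\Fp$ in non-commuting variables $\Xi=\{\xi_a\mid a\in A\}$. We order $\Xi^*$ by length and then lexicographically. For $0\ne f\in\cM$, the \emph{leading word} $\lw(f)$ is the least word occurring in $f$, the \emph{order} $\ord(f)$ is its length, and the \emph{leading form} is the homogeneous part of $f$ of degree $\ord(f)$. We put $\ord(0)=\infty$. Note that $\lw(fg)=\lw(f)\lw(g)$. For a subspace $V\subseteq\cM$ we set
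$$\ord_V(f)=\sup\{\ord(f-v)\mid v\in V\}.$$
For $K\le\cG$, the leading forms of the elements $k-1$ of order $n$, with $k\in K$, form together with $0$ a vector space. The sum of these spaces is a restricted Lie algebra $\mathfrak{L}(K)$. The free associative algebra $\Fp\gen{\Xi}$ is the restricted enveloping algebra of $\mathfrak{L}(\cG)$; see \cite[Chapter 12]{DDMS}.

The following fact about the lower central series is well known.

\begin{Lemma}\label{width} Let $K=\gen{k_1,\dots,k_r}$ be a pro-$p$ group. Then
$$\ga_{j+1}(K)=\{[k_1,h_1]\cdots[k_r,h_r]\mid h_i\in\ga_j(K)\}\quad(j\ge1)$$
and $k_1\cdots k_r\,\ga_2(K)=\{k_1^{h_1}\cdots k_r^{h_r}\mid h_i\in K\}$.
\end{Lemma}
\begin{proof} The map $(g_i)\mapsto\prod[k_i,g_i]$ induces an epimorphism of $\ga_s(K)^r$ onto $\ga_{s+1}(K)/\ga_{s+2}(K)$. Replacing each $h_i$ with $h_ig_i$, where $g_i\in\ga_s(K)$, multiplies either of the products in the statement by $\prod[k_i,g_i]$ modulo $\ga_{s+2}(K)$. Both claims follow by successive approximation and compactness.
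\end{proof}

\section{Constructing malnormal subgroups}\label{malnormal}
\subsection{Translates of a covering graph}
For the variety of all finite groups, the next result is a special case of a theorem of Wilton and Zalesski{\u\i} \cite{WZ}. Covering graphs give a short proof for every $\fV$.

\begin{Prop}\label{closure} Let $H\le F$ be finitely generated, malnormal and $\fV$-extendible. Then $\ol H$ is malnormal in the pro-$\fV$ completion $\cG$ of $F$.
\end{Prop}
\begin{proof} Suppose that $g\notin\ol H$ and that $x\ne1$ and $x'=x^g$ both lie in $\ol H$. Then $\cH^\cG$ and $g\cH^\cG$ are invariant under $x$. We consider finite quotients $G$ of $\cG$ with $G\twoheadrightarrow T$, $[x]_G\ne1$ and $[g]_G\notin[H]_G$; these form a cofinal family. When working in $\Ga(G)$ we omit the brackets.

We claim that $\cH^G$ meets $g\cH^G$. Let $m$ be the order of $x$ in $G$, let $p$ be a prime divisor of $m$, and let $c$ be the edge count modulo $p$. From $xg=gx'$ and \eqref{chain} we get
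$$c(x)-g\,c(x')=(1-x)\,c(g).$$
Multiplication by $\sigma=1+x+\dots+x^{m-1}$ gives $\sigma c(x)=\sigma g\,c(x')$. The left side is supported in $\cH^G$ and the right side in $g\cH^G$. If these graphs are disjoint, then $\sigma c(x)=0$. Since $\gen{x}$ acts freely on the edges, it follows that $c(x)=(x-1)d$ for some chain $d$. Taking boundaries, we see that $1-\partial d\in\Fp[G]$ is fixed by $x$. The sum of its coefficients is therefore a multiple of $m$, hence $0$ in $\Fp$. But this sum is $1$. This proves the claim.

By compactness, $\cH^\cG\cap g\cH^\cG$ contains a vertex $y$, and hence also $xy$. Since $\Ga(\cG)$ is tree-like, the intersection is connected. Fix $G$ as above. Then some reduced word $w$ labels a path from $y$ to $xy$ inside $\cH^G\cap g\cH^G$, and $w$ is non-empty because $[x]_G\ne1$. In $\cH$, the word $w$ labels closed paths at
$$\rho(y)=\rho(xy)\quad\text{and}\quad\rho(g\inv y)=\rho(x'g\inv y)=\rho(g\inv xy).$$
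These two vertices are distinct since $[g]_G\notin[H]_G$. This contradicts the malnormality of $H$.
\end{proof}

\subsection{Non-overlapping tuples}\label{overlap}
In this subsection $\cG$ is a free pro-$p$ group of finite rank. Let $k_1,\dots,k_r\in\cG\setminus\{1\}$, and put $\omega_i=\lw(k_i-1)$ and $\Omega=\{\omega_1,\dots,\omega_r\}$. We call $(k_1,\dots,k_r)$ \emph{non-overlapping} if an occurrence of $\omega_i$ and an occurrence of $\omega_j$ in a word can share a position only if $i=j$ and the occurrences coincide. Fix such a tuple, let $K=\gen{k_1,\dots,k_r}$, and let $X_i$ be the leading form of $k_i-1$.

For $w\in\Xi^*$ let $\til w\in\cM$ be obtained by substituting $k_i-1$ for every occurrence of $\omega_i$ in $w$, for all $i$. Then
$$\lw(\til w)=w\quad\text{and}\quad\til{u\omega_iv}=\til u\,(k_i-1)\,\til v.$$
So each $f\in\cM$ has a unique expansion $\sum c_w\til w$, and $\lw(f)$ is the least $w$ with $c_w\ne0$. We shall use the following closed subspaces, each spanned topologically by some of the $\til w$:
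\begin{itemize}
\item the closed subalgebra $\cB$ generated by $K$, for which $w\in\Omega^*$;
\item $\cI_1=\sum(k_i-1)\cM$, for which $w\in\Omega\Xi^*$;
\item $\cI_2=\sum\cM(k_i-1)$, for which $w\in\Xi^*\Omega$;
\item the $\cB$-bimodule $\cI=\cI_1+\cI_2$.
\end{itemize}
We have $l-1\in\cI_1\cap\cI_2$ for all $l\in K$. The algebra $\cB$ is a power series algebra in the $k_i-1$, so $K$ is free on $k_1,\dots,k_r$. The leading forms of the elements of $\cB$ span the free algebra $\cB_0=\Fp\gen{X_1,\dots,X_r}$.

\begin{Lemma}\label{bimodule}
\begin{enumerate}
\item If $Z_1,\dots,Z_r\in\Fp\gen{\Xi}$ do not all lie in $\cB_0$, then $\sum(X_iZ_i-Z_iX_i)\notin\cB_0$.
\item If $0\ne W\in\cB_0$ has no constant term and $Z\in\Fp\gen{\Xi}\setminus\cB_0$, then $WZ-ZW\notin\cB_0$.
\end{enumerate}
\end{Lemma}
\begin{proof} Each word outside $\Omega^*$ factors uniquely as $umv$, where $u,v\in\Omega^*$ and $m$ is a non-empty word with no prefix or suffix in $\Omega$. Hence $\Fp\gen{\Xi}/\cB_0$ has a basis consisting of the products $UMV$, where $U,V$ are monomials in the $X_i$ and $M$ is the leading form of some such $\til m$. Call the number of factors of $U$ the \emph{height} of $UMV$.

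In (1), let $s$ be the greatest height occurring in the $Z_i$. All heights in $\sum Z_iX_i$ are at most $s$. The part of height $s+1$ of $\sum X_iZ_i$ is non-zero, because the basis elements $X_iUMV$ are pairwise distinct. The proof of (2) is the same, using those monomials of $W$ which have the greatest number of factors.
\end{proof}

Call $h\in\cG\setminus K$ \emph{reduced} if $\ord(h-1)\ge\ord(kh-1)$ for all $k\in K$. Since $K$ is closed, every coset $Kz\ne K$ contains a reduced element.

\begin{Lemma}\label{reduced} Let $h$ be reduced, let $n=\ord(h-1)$, and let $Z$ be the leading form of $h-1$. Then $Z\notin\cB_0$ and $\ord_{\cI_1}(h\inv-1)=\ord_{\cI_2}(h-1)=n$.
\end{Lemma}
\begin{proof} If $Z$ were the leading form of $k-1$ with $k\in K$, then $k\inv h-1$ would have order greater than $n$. So $Z\in\mathfrak{L}(\cG)\setminus\mathfrak{L}(K)$. By the restricted Poincar\'e--Birkhoff--Witt theorem, $Z$ lies neither in the right nor in the left ideal of $\Fp\gen{\Xi}$ generated by $\mathfrak{L}(K)$. These ideals contain the leading forms of all elements of $\cI_1$ and of $\cI_2$, respectively, and they contain all forms of positive degree in $\cB_0$. As $h\inv-1$ has leading form $-Z$, the assertions follow.
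\end{proof}

\begin{Prop}\label{orders} Let $h$ be reduced and $1\ne l\in K$. Put $n=\ord(h-1)$ and $e=\ord(l-1)$. Then
$$\ord_\cB(l^h)=n+e\quad\text{and}\quad\ord_\cI(l^h-1)=2n+e.$$
In particular, $K$ is malnormal in $\cG$.
\end{Prop}
\begin{proof} We have
\begin{equation}\label{conj}
l^h-l=h\inv\bigl((l-1)(h-1)-(h-1)(l-1)\bigr).
\end{equation}
This has order at least $n+e$. Its part of degree $n+e$ is $WZ-ZW$, where $W\in\cB_0$ and $Z\notin\cB_0$ are the leading forms of $l-1$ and $h-1$. The first equality follows from Lemma~\ref{bimodule}(2), and it implies malnormality.

For the second, delete from the expansion of $h\inv-1$ all terms $\til w$ with $w\in\Omega\Xi^*$, and from that of $h-1$ all terms with $w\in\Xi^*\Omega$. Call the results $f$ and $f'$. Both have order $n$ by Lemma~\ref{reduced}. Modulo $\cI$ we have
$$l^h-1=h\inv(l-1)h\equiv(h\inv-1)(l-1)(h-1)\equiv f\,(l-1)\,f'.$$
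The leading word of the last product is $\lw(f)\lw(l-1)\lw(f')$. It has length $2n+e$, and its middle factor lies in $\Omega^+$. A prefix belonging to $\Omega$ could neither lie within $\lw(f)$ nor overlap the middle factor, so there is none. Likewise there is no suffix in $\Omega$. Hence this term cannot be removed by subtracting an element of $\cI$.
\end{proof}

Comparing the two orders leads to an equation which defines $K$.

\begin{Thm}\label{equation} Let $1\ne u\in\ga_2(K)$, and suppose that $e=\ord(u-1)$ exceeds $d=\max|\omega_i|$. Then $z\in\cG$ lies in $K$ if and only if there are $g_1,\dots,g_r\in\cG$ with
\begin{equation}\label{eq}
k_1\cdots k_r\,u^z=k_1^{g_1}\cdots k_r^{g_r}.
\end{equation}
\end{Thm}
\begin{proof} For $z\in K$ a solution exists by Lemma~\ref{width}. Suppose that $z\notin K$ and that both sides of \eqref{eq} are equal to $s$. Write $z=kh$ with $k\in K$ and $h$ reduced, and put $n=\ord(h-1)$. Left multiplication by an element of $K$ changes neither $\ord_\cB$ nor the class modulo $\cI$. So Proposition~\ref{orders}, applied to $l=u^k$, gives
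\begin{equation}\label{left}
\ord_\cB(s)=n+e,\qquad\ord_\cI(s-1)=2n+e.
\end{equation}

Next write $k_i^{g_i}=l_i^{h_i}$, where $l_i$ is a conjugate of $k_i$ in $K$ and $h_i$ is reduced or equal to $1$. The leading form of $l_i-1$ is again $X_i$. Not all $h_i$ are $1$, as $s\notin K$. Let
$$m=\min_i\bigl(\ord(h_i-1)+|\omega_i|\bigr),\qquad t_i=(l_i-1)(h_i-1)-(h_i-1)(l_i-1).$$
Then $t_i\in\cI$ and $\ord(t_i)\ge m$. By \eqref{conj} we have $l_i^{h_i}=l_i+t_i+(h_i\inv-1)t_i$, and $h_i\inv-1$ has order at least $\max(1,m-d)$. Multiplying out,
$$s=l_1\cdots l_r+\sum_i l_1\cdots l_{i-1}\,t_i\,l_{i+1}\cdots l_r+\varepsilon,\qquad\ord(\varepsilon)\ge\max(m+1,2m-d).$$
The part of degree $m$ of the middle sum is $\sum(X_iZ_i-Z_iX_i)$. Here $Z_i$ is the leading form of $h_i-1$ if the minimum $m$ is attained at $i$, and $Z_i=0$ otherwise. Lemmas \ref{bimodule}(1) and \ref{reduced} yield $\ord_\cB(s)=m$. Moreover $s-1-\varepsilon\in\cI$, whence $\ord_\cI(s-1)\ge2m-d$. In view of \eqref{left} this says that $2n+e\ge2(n+e)-d$. Thus $e\le d$, a contradiction.
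\end{proof}

We need a supply of non-overlapping tuples. For letters $\xi<\eta$, the words $\xi^2\eta^j\xi\eta^{4-j}$, $j=1,2,3$, are Lyndon words. Their standard bracketings define iterated group commutators $r_j(x,y)$, and $r_j(1+\xi,1+\eta)-1$ has leading word $\xi^2\eta^j\xi\eta^{4-j}$ \cite{CFL}.

\begin{Lemma}\label{lyndon} Let $(x,y)$ be a non-overlapping pair for which $\alpha=\lw(x-1)$ and $\beta=\lw(y-1)$ have equal length and $\alpha<\beta$. Then the triple $(r_1(x,y),r_2(x,y),r_3(x,y))$ is non-overlapping. The corresponding leading words are $\alpha^2\beta^j\alpha\beta^{4-j}$, and they increase with $j$.
\end{Lemma}
\begin{proof} The substitution $\xi\mapsto\alpha$, $\eta\mapsto\beta$ is strictly order preserving, which gives the leading words. Two occurrences of them which share a position must be aligned along the blocks $\alpha$ and $\beta$. Each word consists of seven blocks, ends with $\beta$, and has two consecutive blocks $\alpha$ only at its beginning. So the occurrences coincide.
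\end{proof}

\subsection{Embedding projective groups}
We return to an arbitrary variety $\fV$.

\begin{Lemma}\label{countable} A free pro-$\fV$ group $\cG$ of finite rank at least $2$ has a malnormal subgroup which is free pro-$\fV$ of rank $\aleph_0$.
\end{Lemma}
\begin{proof} Let $\fV$ involve $p$. In the free pro-$p$ group on $x,y$, the subgroup $K=\gen{r_1,r_2,r_3}$ is malnormal and free of rank $3$, by Proposition~\ref{orders} and Lemma~\ref{lyndon}. Let $H_0$ be its intersection with the abstract free group on $x,y$. This is the pro-$p$ closure of a finitely generated subgroup, so it is finitely generated and extendible with a $p$-group. It is malnormal, and it has rank $3$ because its closure is $K$.

Let $Y$ be a finite basis of a free pro-$\fV$ group $L$. Each of the following operations turns $Y$ into a basis of a malnormal free pro-$\fV$ subgroup of $L$:
\begin{enumerate}
\item applying a Nielsen transformation;
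\item deleting an element;
\item replacing two elements $x,y$ with a basis of $H_0$.
\end{enumerate}
For (2) and (3) we apply Proposition~\ref{closure}. In (2) the core graph has one vertex. In (3) it is the core graph of $H_0$, with a loop at the base point for each further letter. Letting these letters act trivially shows extendibility. Each of them labels only one edge, so it cannot occur in a word which is readable from two distinct vertices. This shows malnormality.

Let $U_1\ge U_2\ge\cdots$ be open normal subgroups of $\cG$ with trivial intersection. Let $L_0$ be generated by two basis elements $x_0,y_0$. We construct malnormal subgroups $L_0\ge L_1\ge\cdots$ such that $L_i$ is free on $a_1,\dots,a_i,x_i,y_i$ and
$$a_i,x_i,y_i\in U_i\cap\gen{x_{i-1},y_{i-1}}.$$
Given $L_{i-1}$, use (3) repeatedly to replace $x_{i-1},y_{i-1}$ with more than $3|\cG/U_i|$ elements. Four of these, say $z_0,\dots,z_3$, lie in one coset of $U_i$. By (1) and (2) we may take $z_0\inv z_1,z_0\inv z_2,z_0\inv z_3$ for $a_i,x_i,y_i$.

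The group $L=\bigcap L_i$ is malnormal. It equals $\gen{a_1,a_2,\dots}$, because $L_i\le\gen{a_1,\dots,a_i}U_i$ for all $i$. The sequence $(a_j)$ converges to $1$. A map from $\{a_j\mid j\ge1\}$ to a group in $\fV$ which sends $a_j$ to $1$ for all $j>i$ extends to a morphism of $L_i$, by $x_i,y_i\mapsto1$. So $L$ is free on the $a_j$.
\end{proof}

\begin{Thm}\label{embedding} Let $\cG$ be a free pro-$\fV$ group of rank at least $2$ and of weight $\kappa$. Every projective pro-$\fV$ group $P$ of weight at most $\kappa$ is isomorphic to a malnormal subgroup of $\cG$.
\end{Thm}
\begin{proof} By Lemma~\ref{countable} we may assume that $\cG$ has infinite rank, which is then $\kappa$. The factors of a free pro-$\fV$ product are malnormal \cite[Theorem 9.1.12]{RZbook}. So it suffices to show that $\cG'=P\amalg\cG$ is isomorphic to $\cG$.

A pro-$\fV$ group of infinite weight $\kappa$ is free of rank $\kappa$ if each of its finite embedding problems in $\fV$ with non-trivial kernel has $\kappa$ surjective solutions \cite[Section 25.1]{FJ}. Let $\cG'\twoheadrightarrow G\twoheadleftarrow G_1$ be such a problem. The morphism lifts on $P$ by projectivity. Finitely many basis elements of $\cG$ have non-trivial image in $G$, and we lift these images arbitrarily. There are $\kappa$ ways to map the remaining basis elements onto the kernel of $G_1\to G$, with almost all of them going to $1$. Each gives a surjective solution.
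\end{proof}

\section{Elementary theories}\label{theories}
\subsection{Varieties involving two primes}
Let $\fV$ involve distinct primes $p$ and $q$. Let $\cG$ be a free pro-$\fV$ group of rank at least $2$. Its weight $\kappa$ is the maximum of the rank and $\aleph_0$. For $k,k'\in\cG$ put
$$W(k,k')=N_\cG(C)\big/\bigl(C\cdot C_\cG(C)\bigr),\quad\text{where }C=C_\cG(k,k').$$
This is a profinite group of weight at most $\kappa$. It is interpreted in $\cG$ by fixed formulas with parameters $k,k'$.

\begin{Prop}\label{sections} Every pro-$q$ group $Q$ of weight at most $\kappa$ is isomorphic to $W(k,k')$ for some $k,k'\in\cG$.
\end{Prop}
\begin{proof} Write $Q=E/D$, where $E$ is free pro-$q$ of weight at most $\kappa$ and $D$ contains two elements $k,k'$ of a basis. Let $N$ be the free pro-$p$ group on the profinite space $Q$. The action of $E$ on $Q$ by translation induces an action on $N$, and we put $P=N\rtimes E$. The Sylow subgroups of $P$ are free, so $P$ is projective. By Theorem~\ref{embedding} we may assume that $P$ is a malnormal subgroup of $\cG$. Centralizers and normalizers of non-trivial subgroups of $P$ can then be computed in $P$.

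The elements $k,k'$ centralize $N$, and their common centralizer in $E$ is trivial. So $C_\cG(k,k')=N$, and $N_\cG(N)=P$. The kernel of the action of $E$ on the abelianization of $N$ is $D$, and $D$ centralizes $N$. Therefore $N\cdot C_\cG(N)=ND$, and $W(k,k')=P/ND\cong Q$.
\end{proof}

By a \emph{digraph} we mean a non-empty set with a binary relation.

\begin{Thm}\label{spectrum} To every monadic second order sentence $\varphi$ about digraphs one can effectively assign a first order sentence $\varphi^*$ about groups, independent of $\fV$ and $\cG$, with the following property: $\cG$ satisfies $\varphi^*$ if and only if $\varphi$ has a model of cardinality at most $\kappa$.
\end{Thm}
\begin{proof} Let $Q$ be a profinite group with centre $R$, and let $s,t\in Q$. As in \cite{Mal}, consider the relation on $R$ given by
$$z_1\odot z_2=z_3\iff\exists x\in C_Q(s)\ \exists y\in C_Q(t)\colon\ [x,t]=z_1,\ [s,y]=z_2,\ [x,y]=z_3.$$
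Call $(Q,s,t)$ \emph{admissible} if the following first order conditions hold:
\begin{itemize}
\item the group operation and $\odot$ make $R$ an associative ring with unit;
\item $J=\{z\in R\mid z\odot z=0\}$ is a proper ideal with $J^2=0$;
\item $R/J$ is commutative.
\end{itemize}
By compactness the graph of $\odot$ is closed. So for an admissible triple $\odot$ is continuous and $R/J$ is a commutative profinite ring. Such a ring is a direct product $\prod_{x\in X}R_x$ of local rings. Its idempotents correspond to \emph{all} subsets of $X$, and its primitive idempotents $e_x$ to the points of $X$. If $Q$ has weight at most $\kappa$, then $|X|\le\kappa$. Since $J$ is an $R/J$-bimodule, we obtain a digraph on $X$ by declaring $(x,y)$ an edge if $e_xJe_y\ne0$. Monadic second order statements about this digraph translate uniformly into first order statements about $(Q,s,t)$.

Let $\varphi^*$ say that, for some $k,k'$ and some $s,t\in W(k,k')$, the triple $(W(k,k'),s,t)$ is admissible and its digraph satisfies $\varphi$. The `only if' part is then clear.

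Conversely, let $(X,E)$ be a model of $\varphi$ with $|X|\le\kappa$. Make $\mathbb{F}_q^E$ a bimodule over the ring $\mathbb{F}_q^X$ by $(fmf')(x,y)=f(x)m(x,y)f'(y)$. Let $R=\mathbb{F}_q^X\oplus\mathbb{F}_q^E$, with the product $(f,m)(f',m')=(ff',fm'+mf')$. The unitriangular group $Q=\mathrm{UT}_3(R)$ is pro-$q$ of weight at most $\kappa$. If $s$ and $t$ are the elementary matrices with entry $1$ in positions $(1,2)$ and $(2,3)$, then the above formulas recover the ring $R$, the ideal $J=\mathbb{F}_q^E$ and the digraph $(X,E)$. Now apply Proposition~\ref{sections}.
\end{proof}

For infinite models, the theorem extends to arbitrary second order sentences by the usual coding. One adds a pairing function, so that relations become sets, and represents the resulting structure by a digraph of the same cardinality.

\begin{Cor}\label{ranks} Let $\fV$ involve at least two primes.
\begin{enumerate}
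\item True second order arithmetic is many-one reducible to the theory of every free pro-$\fV$ group of rank at least $2$.
\item The free pro-$\fV$ group of rank $\aleph_n$, $n\in\NN$, is not elementarily equivalent to any free pro-$\fV$ group of larger rank.
\end{enumerate}
\end{Cor}
\begin{proof} For (1), apply Theorem~\ref{spectrum} to the conjunction of a given sentence with the second order Peano axioms. For (2), apply it to a second order sentence saying that there are more than $\aleph_n$ elements.
\end{proof}

\begin{Problem} Are all free pro-$p$ groups of infinite rank elementarily equivalent, for a fixed prime $p$?
\end{Problem}

\subsection{Free pro-$p$ groups}
For a triple $\mathbf{k}=(k_1,k_2,k_3)$ in a free pro-$p$ group $\cG$ let
$$Z(\mathbf{k})=\{z\in\cG\mid\exists g_1,g_2,g_3\in\cG\colon\ k_1k_2k_3\,[k_2,k_3]^z=k_1^{g_1}k_2^{g_2}k_3^{g_3}\}.$$
This set is closed, and it contains $\gen{k_1,k_2,k_3}$ by Lemma~\ref{width}. We call $\mathbf{k}$ \emph{good} if $Z(\mathbf{k})=\gen{k_1,k_2,k_3}$ and this group is free on $k_1,k_2,k_3$. In finite rank, Theorem~\ref{equation} shows that
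\begin{equation}\label{good}
\text{a non-overlapping triple with }|\omega_1|\le|\omega_2|=|\omega_3|\text{ is good.}
\end{equation}
The next lemma spares us an analysis of $Z(\mathbf{k})$ for other triples.

\begin{Lemma}\label{certificate} There is a first order formula, depending only on $p$, which defines the good triples in every free pro-$p$ group $\cG$. If $\cG$ is non-abelian, then good triples exist.
\end{Lemma}
\begin{proof} The formula says that $Z(\mathbf{k})$ is a subgroup, and that each of its elements has the form
$$k_1^{i_1}k_2^{i_2}k_3^{i_3}\,z_0^p\,[k_1,z_1][k_2,z_2][k_3,z_3]\qquad(z_0,\dots,z_3\in Z(\mathbf{k}))$$
for exactly one $(i_1,i_2,i_3)\in\{0,\dots,p-1\}^3$. By Lemma~\ref{width} a good triple satisfies it. Conversely, suppose that it holds. Then the $k_i$ generate the pro-$p$ group $Z(\mathbf{k})$ modulo its Frattini subgroup, so they generate $Z(\mathbf{k})$. By Lemma~\ref{width} and the uniqueness clause, the Frattini quotient has order $p^3$. As subgroups of free pro-$p$ groups are free, $\mathbf{k}$ is good.

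For existence let $k_j=r_j(x,y)$, where $x,y$ are two basis elements. In finite rank this triple is good by Lemma~\ref{lyndon} and \eqref{good}. In infinite rank, an element $z\notin\gen{k_1,k_2,k_3}$ stays outside this subgroup under the retraction onto a suitable finite part of the basis containing $x$ and $y$. Hence $z\notin Z(\mathbf{k})$ by the case of finite rank.
\end{proof}

From now on let $\cG$ be the free pro-$p$ group on $a,b,c$, with $\xi_a<\xi_b<\xi_c$. Definability refers to the parameters $a,b,c$. The groups $\gen a,\gen b,\gen c$ are the centralizers of the generators, and $\ga_2(\cG)$ and $\ga_3(\cG)$ are definable by Lemma~\ref{width}. We identify $\Zp$ with $\gen a$ via $\la\mapsto a^\la$. Its multiplication is definable: $\la\mu=\nu$ holds if and only if there is $y\in\gen b$ with
$$[a,y]\equiv[a^\mu,b]\quad\text{and}\quad[a^\la,y]\equiv[a^\nu,b]\pmod{\ga_3(\cG)}.$$
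The kernel $N=\gen b\gen c\ga_2(\cG)$ of the retraction $\cG\to\gen a$ is definable as well.

Let $\Lambda=\Zp[[t]]$ and $T=1+t$, and let $a$ act on $\Lambda$ as multiplication by $T$. Consider the morphism $\cG\to\Lambda\rtimes\gen a$ which fixes $a$, sends $b$ to $1\in\Lambda$ and sends $c$ to $0\in\Lambda$. Its restriction $\delta\colon N\to\Lambda$ is the $\Zp$-valued count of the $b$-edges traversed in the Cayley graph of $\cG/N$. It satisfies
$$\delta(gh)=\delta(g)+\delta(h),\qquad\delta(g^{a^\la})=T^\la\delta(g).$$
We do not claim that $\delta$ is definable. It will only serve to rule out unwanted solutions of a formula.

\begin{Prop}\label{finitesets} There is a definable family $(S(u))_{u\in N}$ of subsets of $\Zp$ which includes all finite subsets.
\end{Prop}
\begin{proof} For $\la\in\Zp$ and $g\in N$ put
$$\Phi_\la(g)=g^{a^{1+p\la}}g^{-1-p},\qquad D_\la=\{[h,h']\,\Phi_\la(g)\mid g,h,h'\in N\}\subseteq N.$$
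Let $S(u)$ be the set of all $\la$ for which there exist $x,y\in D_\la$ such that $(a,x,y)$ is good and $u\in Z(a,x,y)$. This family is definable by Lemma~\ref{certificate}.

We first derive a necessary condition. Put $P_\la=T^{1+p\la}-(1+p)\in\Lambda$. Then $\delta(\Phi_\la(g))=P_\la\delta(g)$, so $\delta(D_\la)\subseteq P_\la\Lambda$. For $x,y\in D_\la$, the group $\gen{a,x,y}$ is therefore mapped into $P_\la\Lambda\rtimes\gen a$. Hence
\begin{equation}\label{divides}
\la\in S(u)\ \Longrightarrow\ \delta(u)\in P_\la\Lambda.
\end{equation}

Now let $\la_1,\dots,\la_n\in\Zp$. Define $x_0=b$, $y_0=c$ and
$$x_i=r_1(x_{i-1},y_{i-1})\,\Phi_{\la_i}\bigl(x_{i-1}^{p^3}\bigr),\qquad y_i=r_2(x_{i-1},y_{i-1})\qquad(1\le i\le n).$$
Each $r_j$ is a commutator of two words, so $x_i,y_i\in D_{\la_i}$. We claim that $(x_i,y_i)$ is non-overlapping, with leading words $\alpha_i<\beta_i$ of length $7^i$ in the letters $\xi_b,\xi_c$. This is clear for $i=0$. In the inductive step, the factor $\Phi_{\la_i}(x_{i-1}^{p^3})$ differs from $1$ by a series of order at least $p^37^{i-1}>7^i$. It does not affect the leading word, and so Lemma~\ref{lyndon} gives the claim.

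Since $\lw(a-1)=\xi_a$, each triple $(a,x_i,y_i)$ is non-overlapping, hence good by \eqref{good}. The groups $\gen{a,x_i,y_i}$ form a descending chain, so all of them contain $u=x_n$. Thus $\la_1,\dots,\la_n\in S(u)$.

Conversely, let $\la\in S(u)$. We have $\delta(u)=p^{3n}P_{\la_1}\cdots P_{\la_n}$, and $P_\la$ divides this by \eqref{divides}. Substituting $(1+p)^{1/(1+p\la)}\in1+p\Zp$ for $T$ defines a continuous ring morphism $\Lambda\to\Zp$. It sends $P_\mu$ to $0$ exactly when $\mu=\la$, because $\nu\mapsto(1+p)^\nu$ is injective on $\Zp$. So $\la$ is one of the $\la_i$, and $S(u)=\{\la_1,\dots,\la_n\}$.
\end{proof}

\begin{Cor}\label{naturals} The subset $\NN$ of $\Zp$ is definable, and second order arithmetic is interpretable in $(\cG,a,b,c)$.
\end{Cor}
\begin{proof} A set $S\subseteq\Zp$ is finite if and only if its elements are pairwise incongruent modulo some $\mu\ne0$. This is a first order condition, so by Proposition~\ref{finitesets} we can quantify over the finite subsets of $\Zp$. Now $\la\in\NN$ if and only if there is a finite set $S$ such that $0\in S$ and $\mu+1\in S$ for all $\mu\in S\setminus\{\la\}$.

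The function $n\mapsto p^n$ is definable in $(\NN,+,\cdot)$. The coefficient of $p^n$ in the $p$-adic expansion of $\la$ is non-zero if and only if $\la\equiv m\pmod{p^{n+1}}$ for some $m\in\NN$ with $p^n\le m<p^{n+1}$. In this way the elements of $\Zp$ definably code all subsets of $\NN$.
\end{proof}

The two cases combine to give the main result.

\begin{Thm}\label{main} Let $\fV$ be a non-trivial extension closed variety of finite groups, and let $\cG$ be a free pro-$\fV$ group of finite or infinite rank at least $2$. Then true second order arithmetic is many-one reducible to the elementary theory of $\cG$, taken in the language of groups without constants. In particular, this theory is undecidable. If the rank is finite and membership in $\fV$ is decidable, then the two theories are many-one equivalent.
\end{Thm}
\begin{proof} If $\fV$ involves two primes, use Corollary~\ref{ranks}. Otherwise $\fV$ is the variety of all finite $p$-groups for some $p$. Corollary~\ref{naturals} translates a sentence $\sigma$ of second order arithmetic into a formula $\sigma'(a,b,c)$ about the free pro-$p$ group on $a,b,c$. By Lemma~\ref{certificate}, $\sigma$ is true if and only if $\cG$ satisfies the sentence ``there is a good triple $\mathbf{k}$ such that $\sigma'(\mathbf{k})$ holds in $Z(\mathbf{k})$''.

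Under the additional hypotheses, $\cG$ is the inverse limit of a computable sequence of finite groups. It is then interpretable in second order arithmetic, which gives the converse reduction.
\end{proof}

Our sentences use alternating quantifiers. So the following question is not answered here.

\begin{Problem} Is the existential theory of a non-abelian free pro-$p$ group, or of a non-abelian free profinite group, decidable?
\end{Problem}

\end{document}
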